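\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\1}{{\bf 1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
\begin{Large}
A Noether bound for orbifold models of vertex operator algebras
\end{Large}
\vskip1cm
{\bf Abstract}
\end{center}
\begin{small}
In this article, we determine up to an absolute constant the analogue of Noether's degree bound for vertex operator algebras.
If a simple self-dual vertex operator algebra $V$ of CFT type is strongly generated in weights at most $s$, and $G$ is a finite automorphism group, then $V^G$ is strongly generated in weights at most $10^5s|G|^2$.
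For every $s$ and every value of $|G|$, there is an example which needs a generator of weight $s|G|^2$.
As an application of the method, we bound the generators of every permutation orbifold model of degree $N$ and nonzero central charge by a polynomial in $s$ and $N$.
\end{small}

\section{Introduction}
For a vertex operator algebra $V$ of CFT type, let $\gamma(V)$ be the least integer $s$ such that $V_1\oplus\cdots\oplus V_s$ strongly generates $V$, and put $\gamma(V)=\infty$ if there is none.
A finite automorphism group $G$ of $V$ gives the orbifold model $V^G$.
In this article, we ask how large $\gamma(V^G)$ can be in terms of $\gamma(V)$ and $|G|$.
We prove that if $V$ is simple and self-dual, then
\begin{align}\label{intro1}
\gamma(V^G)\leq 10^5\,\gamma(V)\,|G|^2.
\end{align}
The right hand side involves neither the central charge nor the number of generators.
Lattice vertex operator algebras give $\gamma(V^G)=\gamma(V)|G|^2$ for all values of $\gamma(V)$ and $|G|$, so only the constant in \eqref{intro1} can be improved.

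The model for this question is Noether's theorem \cite{Noether}.
If a commutative graded $\C$-algebra is generated in degrees at most $s$, then its $G$-invariants are generated in degrees at most $s|G|$.
This reduces the search for generators to a finite computation whose size is known in advance.
The same bound is false for vertex operator algebras, since the $\Z_2$-orbifold model of the rank one Heisenberg algebra needs a generator of weight $4$ (\cite{DN}).
Nor can a bound be read off from the classical limit, whose invariants are in general not finitely generated as a differential algebra (\cite{BFH}, \cite{Linshaw13}).

The qualitative theory is by now well developed.
The $C_2$-cofiniteness of $V^G$, for simple $C_2$-cofinite $V$, was proved by Abe for $2$-cycle permutation orbifold models (\cite{Abe11}, \cite{Abe13}) and by Miyamoto for solvable groups (\cite{Miyamoto}).
Linshaw proved strong finite generation for orbifold models of Heisenberg algebras, and of affine vertex algebras at generic level (\cite{Linshaw12}, \cite{Linshaw13}).
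Recently Riesen \cite{Riesen} showed that both properties pass from a simple $V$ to $V^G$ for every finite $G$ (see also \cite{GuSun} on permutation orbifold models).
Thus $\gamma(V^G)$ is known to be finite.
Its value has been found for particular algebras and small groups, and the answer may change at special central charges (see \cite{DN}, \cite{MPShao}, \cite{MPSad} for example).
We know of no earlier bound which depends only on $\gamma(V)$ and $|G|$.
Our proof does not use the finiteness theorems above.

We start from an idea in \cite[Sections 4 and 5]{Abe11}.
To eliminate an invariant vector of length two and large weight, Abe passes to a vector of length four and factors it, up to shorter terms, along two different pairings.
The comparison gives relations among the shorter vectors, and a computer calculation shows that they suffice.
We carry out this comparison on correlation functions.
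A generator of weight $w$ assigns a polynomial $P(t)$ to each invariant tensor $t$, and every factorization of $t$ bounds the degree of $P(t)$ in one direction.
If a factor of $t$ is a $G$-module of dimension $n$, we adjoin $n$ auxiliary pairs of fields and compare the pairings by Cramer's rule.
For $n=1$ this is Abe's exchange.
The use of determinantal identities to remove generators goes back to \cite{BFH} and \cite{Linshaw12}.
A count of degrees replaces the computer calculation and gives
\begin{align}\label{intro2}
w\leq 4s\sum_{j=1}^r n_j(r+2n_j),
\end{align}
where $s=\gamma(V)$, and $n_1,\dots,n_r$ are the dimensions of irreducible $G$-modules whose tensor product contains an indecomposable invariant.
This part is valid for reductive groups.

For a finite group, the classical estimates $r\leq|G|$ and $n_j^2\leq|G|$ turn \eqref{intro2} into a bound of order $s|G|^{5/2}$.
To reach the correct exponent we prove a weighted form of Noether's theorem,
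\begin{align}\label{intro3}
n_1+\cdots+n_r\leq 24768\,|G|.
\end{align}
The refinements of Noether's bound in \cite{CD} and \cite{HMP} are stated in terms of the subgroup structure of $G$, and we have not found \eqref{intro3} in the literature.

We have not tried to optimize the constants.
For a simple $V$ which is not self-dual, we obtain $\gamma(V^G)\leq 2\cdot10^5\gamma(V)^2|G|^2$, and we do not know whether the square on $\gamma(V)$ is needed.

The contents are as follows.
Section \ref{sect2} fixes notation and proves a factorization formula for products of vertex operators.
In Section \ref{sect3} we introduce the polynomials $P(t)$, and in Section \ref{sect4} we prove \eqref{intro2}.
In Section \ref{sect5} we prove \eqref{intro3} and \eqref{intro1}, and we treat permutation orbifold models.
Section \ref{sect6} is an appendix containing an estimate for elementary symmetric polynomials.

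\section{Preliminaries}\label{sect2}
We refer to \cite{FBZ} and \cite{LL} for the basic theory.
Every vertex operator algebra $V=\bigoplus_{d\geq0}V_d$ in this article is of CFT type, so $V_0=\C\1$.
We write $|a|$ for the weight of a homogeneous vector $a$, and $\varepsilon(v)$ for the coefficient of $\1$ in $v\in V$.
We set $V_+=\bigoplus_{d\geq1}V_d$ and $V_{\leq s}=V_1\oplus\cdots\oplus V_s$.
A graded subspace $W\subset V_+$ {\it strongly generates} $V$ if the vectors
\begin{align}\label{mono}
a^1_{(-m_1)}\cdots a^r_{(-m_r)}\1\qquad(r\geq0,\ a^i\in W\text{ homogeneous},\ m_i\geq1)
\end{align}
span $V$.
Let $C_1(V)$ be the span of $u_{(-1)}v$ and $L_{-1}u$ for $u,v\in V_+$.
It contains $u_{(-m)}v$ for all $u,v\in V$ and $m\geq2$.

\begin{proposition}\label{KL}{\rm(\cite{KL})}
Every graded subspace $W\subset V_+$ with $V_+=W+C_1(V)$ strongly generates $V$.
\end{proposition}

Suppose that $W$ strongly generates $V$.
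Let $\F_kV$ be the span of the vectors \eqref{mono} with $\sum|a^i|\leq k$.
This is the standard filtration.

\begin{proposition}\label{filt}{\rm(\cite{GN}, \cite{Li})}
Let $u\in\F_kV$ and $v\in\F_lV$.
Then $u_{(m)}v$ lies in $\F_{k+l}V$ for all $m$, and in $\F_{k+l-1}V$ for $m\geq0$.
The $(-1)$-product makes $\bigoplus_k\F_kV/\F_{k-1}V$ a commutative associative algebra, in which the class of \eqref{mono} is the product of the classes of the vectors $a^i_{(-m_i)}\1$.
\end{proposition}

Fix an integer $s\geq1$.
For $t=a^1\otimes\cdots\otimes a^r\in(V_{\leq s})^{\otimes r}$ and $z=(z_1,\dots,z_r)$, we set
\[
A(t;z)=\prod_{i<j}(z_i-z_j)^{2s}\,Y(a^1,z_1)\cdots Y(a^r,z_r),\qquad \Phi(t;z)=A(t;z)\1,
\]
and extend these linearly in $t$.
Since $a^i_{(m)}a^j=0$ for $m\geq2s$, locality shows that $A(t;z)$ is unchanged when the vectors and the variables are permuted simultaneously.
Hence
\[
A(t;z)v\in V[[z]][z_1^{-1},\dots,z_r^{-1}]\quad(v\in V),\qquad \Phi(t;z)\in V[[z]].
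\]
If $t$ is homogeneous of total weight $|t|$, then the coefficient in $\Phi(t;z)$ of a monomial of degree $d$ has weight
\begin{align}\label{weight}
|t|-sr(r-1)+d.
\end{align}
We write $z+x$ for $(z_1+x,\dots,z_r+x)$.
The next lemma is a form of associativity.

\begin{lemma}\label{factor}
For tensors $t',t''$ with variables $z',z''$, the identity
\[
\Phi(t'\otimes t'';z'+x,z'')=\prod_{i,j}(x+z'_i-z''_j)^{2s}\;Y(\Phi(t';z'),x)\,\Phi(t'';z'')
\]
holds in $V((x))[[z',z'']]$.
\end{lemma}
\begin{proof}
Expand $A(t';z'+x)$ in nonnegative powers of $z'$.
Its coefficients are fields in $x$.
For $v\in V$ and large $M$, locality gives
\[
\prod_i(x+z'_i-y)^M\,[A(t';z'+x),Y(v,y)]=0.
\]
By induction on the degree in $z'$, every coefficient is local with $Y(v,y)$.
We also have
\[
A(t';z'+x)\1=e^{xL_{-1}}\Phi(t';z')=Y(\Phi(t';z'),x)\1.
\]
A field which is local with all vertex operators is determined by its value on $\1$ (Goddard's uniqueness theorem, see \cite{FBZ}).
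Thus $A(t';z'+x)=Y(\Phi(t';z'),x)$.
Now substitute $z'+x$ for $z'$ in
$\Phi(t'\otimes t'';z',z'')=\prod_{i,j}(z'_i-z''_j)^{2s}A(t';z')\Phi(t'';z'')$.
\end{proof}

Finally we fix some terminology from invariant theory.
Let $X_1,\dots,X_r$ be irreducible modules of a reductive group $G$.
For $S\subset[r]=\{1,\dots,r\}$ we put $X_S=\bigotimes_{j\in S}X_j$.
A tensor {\it splits along} $S$ if it lies in $(X_S)^G\otimes(X_{[r]\setminus S})^G$.
The sequence $(X_1,\dots,X_r)$ is {\it indecomposable} if $(X_{[r]})^G$ is not spanned by the tensors which split along nonempty proper subsets.
In an indecomposable sequence of length at least $2$, no term is the trivial module.

\section{Linear forms vanishing on $C_1(V^G)$}\label{sect3}
Let $G$ be a reductive group, for instance a finite group, which acts on $V$ by automorphisms and rationally on each $V_d$.
Suppose that $V$ is strongly generated by a graded $G$-submodule $W\subset V_{\leq s}$.

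Let $w\geq1$ be a weight with $V^G_w\not\subset C_1(V^G)$.
We choose a nonzero linear form $\lambda$ on $V^G_w$ which vanishes on $C_1(V^G)\cap V_w$.
We extend it to a $G$-invariant form on $V$ which is zero on $V_d$ for $d\neq w$.
The definition of $C_1(V^G)$ gives
\begin{align}\label{decay}
\lambda(Y(u,x)v)\in\lambda(u)\varepsilon(v)+\varepsilon(u)\lambda(v)+x^{-1}\C[x^{-1}]\qquad\text{for }u,v\in V^G.
\end{align}
For $t\in(V_{\leq s})^{\otimes r}$ we set
\[
P(t)=\lambda(\Phi(t;z)),\qquad P^0(t)=\varepsilon(\Phi(t;z)).
\]
If $t$ is homogeneous, then \eqref{weight} shows that these are homogeneous polynomials in $z$, possibly zero, of degrees
\begin{align}\label{degree}
w+sr(r-1)-|t|\qquad\text{and}\qquad sr(r-1)-|t|
\end{align}
respectively.
For $S\subset[r]$ we put $\partial_S=\sum_{j\in S}\partial/\partial z_j$.

\begin{lemma}\label{cluster}
Let $t=t'\otimes t''$, where $t'$ and $t''$ are $G$-invariant tensors placed in the factors $S$ and $[r]\setminus S$.
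Set $e=2s|S|(r-|S|)$.
Then
\[
\partial_S^{\,e+1}P(t)=0,\qquad \frac1{e!}\,\partial_S^{\,e}P(t)=P(t')P^0(t'')+P^0(t')P(t'').
\]
\end{lemma}
\begin{proof}
The coefficients of $\Phi(t';z')$ and $\Phi(t'';z'')$ lie in $V^G$.
Apply $\lambda$ to Lemma \ref{factor} and use \eqref{decay}.
The product in that lemma is monic of degree $e$ in $x$.
Hence $P(t)(z'+x,z'')$ has degree at most $e$ in $x$, and its coefficient of $x^e$ is $P(t')P^0(t'')+P^0(t')P(t'')$.
Taylor's formula gives both assertions.
\end{proof}

Next we show that $\lambda$ is detected on an indecomposable sequence.

\begin{lemma}\label{short}
There are homogeneous irreducible submodules $X_1,\dots,X_r$ of $W$ and a tensor $t\in(X_{[r]})^G$ such that $(X_1,\dots,X_r)$ is indecomposable and $P(t)\neq0$.
If $r=1$ then $w\leq s$, and if $r\geq2$ then $w\leq\deg P(t)$.
\end{lemma}
\begin{proof}
Let $k$ be minimal with $\lambda(\F_kV)\neq0$.
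There are homogeneous irreducible submodules $X_1,\dots,X_r$ of $W$ of total weight $k$, and integers $m_i\geq1$, such that $\lambda\circ\theta\neq0$, where
\[
\theta:X_{[r]}\to V,\qquad a^1\otimes\cdots\otimes a^r\mapsto a^1_{(-m_1)}\cdots a^r_{(-m_r)}\1.
\]
The form $\lambda\circ\theta$ is invariant, so $\lambda(\theta(t))\neq0$ for some $t\in(X_{[r]})^G$.

If a tensor splits along a nonempty proper subset, then by Proposition \ref{filt} its image under $\theta$ is congruent modulo $\F_{k-1}V$ to a sum of vectors $u_{(-1)}v$ with $u,v\in V^G_+$.
Such a tensor is killed by $\lambda\circ\theta$.
Hence the sequence is indecomposable.

A monomial $a^1_{(l_1)}\cdots a^r_{(l_r)}\1$ with $a^i\in X_i$ and some $l_i\geq0$ lies in $\F_{k-1}V$.
Therefore $P(t)$ is the product of $\prod_{i<j}(z_i-z_j)^{2s}$ and a polynomial which has $\lambda(\theta(t))$ among its coefficients.
Thus $P(t)\neq0$.

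If $r=1$, then $m_1=1$ because $\lambda(L_{-1}V^G)=0$, and so $w=k\leq s$.
If $r\geq2$, then $k\leq sr\leq sr(r-1)$, and \eqref{degree} gives $w\leq\deg P(t)$.
\end{proof}

\section{On the weights of strong generators of $V^G$}\label{sect4}
We keep $V,G,W$ and $s$ as in Section \ref{sect3}.
For $a\in V_h$ and $b\in V_{h'}$ we define a $G$-invariant pairing by $a_{(h+h'-1)}b=\langle a,b\rangle\1$, and we consider the following condition.
\begin{itemize}
\item[$({\rm N}_s)$] For every nontrivial irreducible submodule $X$ of $W$, there are $1\leq h,h'\leq s$ and $G$-submodules $X'\subset V_h$, $X''\subset V_{h'}$ such that $X'\cong X$ and $\langle\ ,\ \rangle$ is a perfect pairing between $X'$ and $X''$.
\end{itemize}
The purpose of this section is the following theorem.

\begin{theorem}\label{general}
Assume $({\rm N}_s)$, and let $w\geq1$ satisfy $V^G_w\not\subset C_1(V^G)$.
Then there is an indecomposable sequence $(X_1,\dots,X_r)$ of irreducible submodules of $W$ such that
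\[
w\leq4s\sum_{j=1}^rn_j(r+2n_j),\qquad\text{where }n_j=\dim X_j.
\]
\end{theorem}

We take $\lambda$, $X_1,\dots,X_r$ and $t$ as in Lemma \ref{short}.
The theorem will follow from a bound for the degree of $P(t)$ in each variable.

\begin{lemma}\label{onevar}
Assume $({\rm N}_s)$ and $r\geq2$, and set $K_j=n_j\bigl(4s(r+2n_j-2)+1\bigr)$.
If $w>K_j$, then the degree of $P(t)$ in $z_j$ is less than $K_j$.
\end{lemma}

We prepare two lemmas for its proof.
By symmetry we may take $j=1$, and we write $n=n_1$.
Since $r\geq2$, the module $X_1$ is nontrivial.
Let $X'$ and $X''$ be given by $({\rm N}_s)$ for $X_1$, with dual bases $a_1,\dots,a_n$ and $b_1,\dots,b_n$.
We set
\[
\tau=\sum_{\pi,\rho\in S_n}{\rm sgn}(\pi\rho)\;a_{\pi(1)}\otimes\cdots\otimes a_{\pi(n)}\otimes b_{\rho(1)}\otimes\cdots\otimes b_{\rho(n)}.
\]
We attach variables $y_1,\dots,y_n,y'_1,\dots,y'_n$ to these $2n$ factors, and we name each tensor factor after its variable.
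The tensor $\iota=\sum_ia_i\otimes b_i$ is invariant.
If $\iota(y_i,y'_k)$ denotes $\iota$ placed in the indicated factors, then
\begin{align}\label{pairings}
\tau=\sum_{\pi\in S_n}{\rm sgn}(\pi)\bigotimes_{k=1}^n\iota(y_{\pi(k)},y'_k).
\end{align}
In particular $\tau$ is invariant.

\begin{lemma}\label{cramer}
We have $t\otimes\tau=t_1+\cdots+t_n$, where $t_k$ splits along $\{z_1,y'_k\}$.
\end{lemma}
\begin{proof}
Identify $X_1$ with $X'$ by a $G$-isomorphism, and let $\sigma_i$ exchange the factors $z_1$ and $y_i$.
Since $\tau$ is alternating in $y_1,\dots,y_n$, the tensor $(1-\sum_i\sigma_i)(t\otimes\tau)$ is alternating in the $n+1$ factors $z_1,y_1,\dots,y_n$.
Each of them has dimension $n$, so
\[
t\otimes\tau=\sum_{i=1}^n\sigma_i(t\otimes\tau).
\]
Expand the right hand side by \eqref{pairings}.
Every term is the product of $\iota(z_1,y'_k)$, for some $k$, and an invariant tensor in the remaining factors.
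We collect the terms according to $k$.
\end{proof}

\begin{lemma}\label{vev}
$P^0(\tau)\neq0$.
\end{lemma}
\begin{proof}
For $a\in X'$ and $b\in X''$, the series $(y-y')^{h+h'}Y(a,y)Y(b,y')$ can be restricted to $y'=y$, and the result is $Y(a_{(h+h'-1)}b,y)=\langle a,b\rangle\,{\rm id}_V$.
Order the factors of $\tau$ as $y_1,y'_1,\dots,y_n,y'_n$.
We find that $P^0(\tau)$ is divisible by $\prod_i(y_i-y'_i)^{2s-h-h'}$, and that the restriction of the quotient to $y'_i=y_i$ $(1\leq i\leq n)$ is
\[
\prod_{i<j}(y_i-y_j)^{8s}\sum_{\pi,\rho\in S_n}{\rm sgn}(\pi\rho)\prod_{i=1}^n\langle a_{\pi(i)},b_{\rho(i)}\rangle=n!\prod_{i<j}(y_i-y_j)^{8s}.
\]
This is not zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{onevar}]
Set $e=4s(r+2n-2)$ and
\[
D=\prod_{k=1}^n\left(\frac{\partial}{\partial z_1}+\frac{\partial}{\partial y'_k}\right)^{e+1}.
\]
This operator has constant coefficients and order $K_1$.
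By the first assertion of Lemma \ref{cluster}, its $k$-th factor kills $P(t_k)$.
Hence $DP(t\otimes\tau)=0$ by Lemma \ref{cramer}.

On the other hand, $t$ and $\tau$ are both invariant.
We apply the second assertion of Lemma \ref{cluster} with $S=\{z_1,\dots,z_r\}$.
Since $D$ commutes with $\partial_S$, we get
\begin{align}\label{key}
D\bigl(P(t)P^0(\tau)\bigr)+D\bigl(P^0(t)P(\tau)\bigr)=0.
\end{align}
Let $\delta=\deg P^0(\tau)$, and consider the part of \eqref{key} of total degree $\delta$ in the variables $y_i,y'_i$.
By \eqref{degree}, $P(\tau)$ is homogeneous of degree $\delta+w$.
Every monomial of the second summand therefore has degree at least $\delta+w-K_1>\delta$ in these variables.
In the first summand, only the term $(\partial/\partial z_1)^{K_1}$ of $D$ preserves the degree $\delta$.
Thus
\[
P^0(\tau)\left(\frac{\partial}{\partial z_1}\right)^{K_1}P(t)=0,
\]
and Lemma \ref{vev} finishes the proof.
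\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
If $r=1$, then $w\leq s$ by Lemma \ref{short}.
Let $r\geq2$.
If $w>K_j$ for all $j$, then Lemmas \ref{short} and \ref{onevar} give $w\leq\deg P(t)<\sum_jK_j$.
Hence $w\leq\sum_jK_j$ in every case, and $K_j\leq4sn_j(r+2n_j)$.
\end{proof}

It remains to see when the hypothesis holds.
We call $V$ {\it self-dual} if it has a nondegenerate invariant bilinear form.

\begin{proposition}\label{condN}
Let $V$ be simple and $W\subset V_{\leq s}$.
Then $({\rm N}_{2s^2})$ holds.
If $V$ is also self-dual, then $({\rm N}_s)$ holds.
\end{proposition}
\begin{proof}
Let $X$ be a nontrivial irreducible submodule of $W$.
Take a copy $X'\subset V_h$ of $X$ with $h$ minimal, so that $1\leq h\leq s$, and let $0\neq a\in X'$.
By complete reducibility and Schur's lemma, it is enough to find a homogeneous $b$ of the permitted weight with $\langle a,b\rangle\neq0$.

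Suppose first that $V$ is self-dual, with form normalized by $(\1,\1)=1$.
The minimality of $h$ gives $L_1a=0$.
Hence $(a,b)=(-1)^h\langle a,b\rangle$ for $b\in V_h$, and we may take $b\in V_h$.

For the general case, we claim that a nonzero homogeneous $v\in V_+$ is not killed by all weight-lowering modes of vectors in $W$.
Suppose that it is.
We show by induction on $|u|$ that all weight-lowering modes of every homogeneous $u\in V$ kill $v$.
We may assume that $u=c_{(-m)}u'$ with $c\in W$ and $m\geq1$.
A weight-lowering mode of $u$ acts on $v$ as a sum of products of a mode of $c$ and a mode of $u'$, and in each product one factor lowers the weight.
Once this factor is moved to the right, it kills $v$.
The commutators which arise are weight-lowering modes of the vectors $c_{(l)}u'$ with $l\geq0$, whose weights are less than $|u|$.
This completes the induction.
The ideal generated by $v$ is spanned by the vectors $u_{(m)}v$ (see \cite{LL}), so it does not contain $\1$.
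This contradicts simplicity and proves the claim.

By applying the claim at most $h$ times, we find $k\leq h$ and homogeneous $c^1,\dots,c^k\in W$ with $\varepsilon(Y(c^1,z_1)\cdots Y(c^k,z_k)a)\neq0$.
This series lies in a field of iterated Laurent series, so it stays nonzero after multiplication by a nonzero polynomial.
Put $c=c^1\otimes\cdots\otimes c^k$.
Then by Lemma \ref{factor} and \eqref{weight},
\[
\varepsilon\bigl(\Phi(c\otimes a;z+x,0)\bigr)=\prod_i(x+z_i)^{2s}\,\varepsilon\bigl(Y(\Phi(c;z),x)a\bigr)
\]
is a nonzero polynomial in $x,z$ of degree $d=sk(k+1)-|c|-h$.
Hence some coefficient $b$ of $\Phi(c;z)$ in degree at most $d$ satisfies $\varepsilon(Y(b,x)a)\neq0$.
By \eqref{weight} we have $|b|\leq2sk-h\leq2s^2$, and skew symmetry gives $\langle a,b\rangle=\pm\langle b,a\rangle\neq0$.
\end{proof}

Let $\beta(W)$ be the least integer such that the algebra ${\rm Sym}(W^{\oplus m})^G$ is generated in degrees at most $\beta(W)$ for every $m$.
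It is finite by Hilbert's theorem and Weyl's polarization theorem (\cite{Weyl}).
By considering multilinear invariants, we see that an indecomposable sequence of submodules of $W$ has length at most $\beta(W)$.
Proposition \ref{KL} and Theorem \ref{general} now give the following.

\begin{corollary}\label{reductive}
Assume $({\rm N}_s)$.
Let $\beta=\beta(W)$, and let $n$ be the largest dimension of an irreducible submodule of $W$.
Then $\gamma(V^G)\leq4s\beta n(\beta+2n)$.
\end{corollary}

For $O(n)$ acting on the rank $n$ Heisenberg algebra, the bound is $16n(n+1)$.
In this example $\gamma(V^G)\geq n^2+3n$, because the generators of weights $2,4,6,\dots$ satisfy no relation below weight $n^2+3n+2$ (\cite{Linshaw12}).
Thus the order of growth in $n$ is correct.

\section{The Noether bound for finite groups}\label{sect5}
In this section $G$ is finite.
We first prove \eqref{intro3}, which is a statement about representations of $G$ alone.

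\begin{theorem}\label{weighted}
If $(X_1,\dots,X_r)$ is an indecomposable sequence of irreducible $G$-modules, then
\[
r\leq|G|\qquad\text{and}\qquad\sum_{j=1}^r\dim X_j\leq24768\,|G|.
\]
\end{theorem}

The first inequality is Noether's.
For abelian groups it is proved by counting the subset sums of a zero-sum free sequence, and such a sequence has many subset sums when it has many distinct terms (\cite{Olson}).
We imitate this in a Hilbert space, where Schur's orthogonality relations take the place of distinctness.

We give each $X_j$ an invariant Hermitian inner product.
There is a unit vector $\psi\in(X_{[r]})^G$ orthogonal to all tensors which split along nonempty proper subsets.
Let $g_j$ denote the action of $g\in G$ on the $j$-th factor, and let $\Pi_S=|G|^{-1}\sum_g\prod_{j\in S}g_j$.
Then $\Pi_S$ is an orthogonal projection and $\Pi_S\psi$ splits along $S$.
Hence
\begin{align}\label{harm}
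\Pi_S\psi=0\qquad\text{for }\emptyset\neq S\subset[r-1].
\end{align}

Let $\T$ be the unit circle.
For each $g$, the operators $g_1,\dots,g_{r-1}$ are unitary and commute.
For $\zeta\in\T^{r-1}$, let $\psi_{g,\zeta}$ be the component of $\psi$ in their joint eigenspace with eigenvalues $\zeta$.
We define a finitely supported probability measure $\mu$ on $\T^{r-1}$ by
\[
\mu(\{\zeta\})=\frac1{|G|}\sum_{g\in G}\|\psi_{g,\zeta}\|^2.
\]
We write $\zeta_S=\prod_{j\in S}\zeta_j$ and $\|f\|^2=\int|f|^2d\mu$, and we abbreviate $f(1,\dots,1)$ to $f(1)$.
The term $g=1$ shows that
\begin{align}\label{atom}
|f(1)|^2\leq|G|\,\|f\|^2
\end{align}
for every function $f$.
By \eqref{harm},
\begin{align}\label{moment}
\int\zeta_S\,d\mu=0\qquad\text{for }\emptyset\neq S\subset[r-1].
\end{align}
If $X$ is irreducible of dimension $n$, then by Schur's relations the operator $|G|^{-1}\sum_gg\otimes g^{-1}$ on $X\otimes X$ is $1/n$ times the flip.
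Therefore
\begin{align}\label{corr}
\left|\int\zeta_i\overline{\zeta_j}\,d\mu\right|\leq\frac1n\qquad\text{if }i\neq j,\ X_i\cong X_j\text{ and }\dim X_i=n.
\end{align}

Let $J\subset[r-1]$ and $\kappa>0$.
A {\it test function of size $\kappa$ on $J$} is a linear combination $f$ of the monomials $\zeta_S$ with $\emptyset\neq S\subset J$ such that $f(1)=\kappa$ and $\|f\|^2\leq\kappa$.

\begin{lemma}\label{add}
If disjoint subsets $J_1,\dots,J_p$ of $[r-1]$ carry test functions of sizes $\kappa_1,\dots,\kappa_p$, then $1+\sum_i\kappa_i\leq|G|$.
\end{lemma}
\begin{proof}
Let $f_1,\dots,f_p$ be the test functions, and set
\[
f=1+f_1+\zeta_{J_1}f_2+\zeta_{J_1\cup J_2}f_3+\cdots+\zeta_{J_1\cup\cdots\cup J_{p-1}}f_p.
\]
If $\zeta_S$ occurs in one summand and $\zeta_{S'}$ in a later one, then $S\subsetneq S'$ and $\zeta_{S'}\overline{\zeta_S}=\zeta_{S'\setminus S}$.
Thus the summands are orthogonal by \eqref{moment}, and $\|f\|^2\leq1+\sum\kappa_i=f(1)$.
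Now \eqref{atom} gives $f(1)\leq|G|$.
\end{proof}

\begin{lemma}\label{block}
Let $J\subset[r-1]$ have $144n$ elements, and suppose that the modules $X_j$ for $j\in J$ are mutually isomorphic of dimension $n$.
Then $J$ carries a test function of size $n^2/171$.
\end{lemma}

The proof of Lemma \ref{block} is postponed to the Appendix.

\begin{proof}[Proof of Theorem \ref{weighted}]
The function $\zeta_j$ is a test function of size $1$ on $\{j\}$.
Hence $r\leq|G|$ by Lemma \ref{add}.

For each irreducible module $X$, we form as many disjoint blocks of size $144\dim X$ as possible from the indices $j\leq r-1$ with $X_j\cong X$.
Let $n_J$ be the dimension belonging to a block $J$.
Lemmas \ref{add} and \ref{block} give $\sum_Jn_J^2\leq171|G|$.
So the indices in blocks contribute at most $144\cdot171|G|$ to $\sum_j\dim X_j$.
For each $X$, at most $144\dim X$ indices $j\leq r$ with $X_j\cong X$ lie in no block.
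Together they contribute at most $144\sum_X(\dim X)^2=144|G|$.
The total is at most $144\cdot172|G|=24768|G|$.
\end{proof}

We come to the main theorem.

\begin{theorem}\label{main}
Let $V$ be a simple vertex operator algebra of CFT type with $\gamma(V)\leq s$, and let $G$ be a finite automorphism group of $V$.
\begin{enumerate}
\item[{\rm(1)}] If $V$ is self-dual, then $\gamma(V^G)\leq10^5s|G|^2$.
If moreover $G$ is abelian, then $\gamma(V^G)\leq4s|G|(|G|+2)$.
\item[{\rm(2)}] In general, $\gamma(V^G)\leq2\cdot10^5s^2|G|^2$.
\item[{\rm(3)}] For all $s,N\geq1$, there are a simple self-dual $V$ and a group $G$ of order $N$ with $\gamma(V)=s$ and $\gamma(V^G)=sN^2$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) We take $W=V_{\leq s}$.
Condition $({\rm N}_s)$ holds by Proposition \ref{condN}.
Let $w\geq1$ satisfy $V^G_w\not\subset C_1(V^G)$.
Since $n_j^2\leq|G|$, Theorems \ref{general} and \ref{weighted} give
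\[
w\leq4s\Bigl(r\sum_jn_j+2\sum_jn_j^2\Bigr)\leq4s(24768+2)|G|^2<10^5s|G|^2.
\]
If $G$ is abelian, then every $n_j$ is $1$ and $w\leq4sr(r+2)$ with $r\leq|G|$.
Proposition \ref{KL} for $V^G$ proves (1).

(2) The same argument applies to $W=V_{\leq s}\subset V_{\leq2s^2}$ with the condition $({\rm N}_{2s^2})$.

(3) Let $V=V_{\Z\alpha}$ be the lattice vertex operator algebra with $(\alpha,\alpha)=2s$.
It is simple and self-dual, and it is strongly generated by $\alpha(-1)\1$ and $e^{\pm\alpha}$.
In weights less than $s$ it coincides with its Heisenberg subalgebra, so $\gamma(V)=s$.
The automorphism $\exp(\pi\sqrt{-1}\,\alpha(0)/(sN))$ has order $N$, and its fixed point subalgebra is $V_{\Z N\alpha}$.
By the same reasoning, $\gamma(V_{\Z N\alpha})=sN^2$.
\end{proof}

As an application of Corollary \ref{reductive}, we return to permutation orbifold models.
Here $|G|$ may be as large as $N!$, but the bound is polynomial in $N$, and simplicity is not needed.

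\begin{theorem}\label{perm}
Let $s,N\geq2$, and let $V$ be a vertex operator algebra of CFT type with central charge $c\neq0$ and $\gamma(V)\leq s$.
Then
\[
\gamma\bigl((V^{\otimes N})^{S_N}\bigr)\leq12sN^3,\qquad\gamma\bigl((V^{\otimes N})^G\bigr)\leq sN^4(N+4)
\]
for every subgroup $G$ of $S_N$.
\end{theorem}
\begin{proof}
Let $a^{[i]}\in V^{\otimes N}$ have $a$ in the $i$-th factor and $\1$ in the others.
The vectors $a^{[i]}$ with $a\in V_{\leq s}$ span a strongly generating subspace $W$, which is a direct sum of copies of the permutation module $\C^N$.
The Virasoro vector $\omega$ satisfies $\langle\omega^{[i]},\omega^{[j]}\rangle=\delta_{i,j}c/2$.
Hence $({\rm N}_s)$ holds with $h=h'=2$, and Corollary \ref{reductive} applies with $n\leq N$.

Let $R=\C[x_i^p\mid1\leq i\leq N,\ 1\leq p\leq m]$.
The algebra $R^{S_N}$ is generated by the polarized elementary symmetric polynomials (\cite{Weyl}).
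Thus $\beta(W)\leq N$ for $G=S_N$, which gives the first bound.

For general $G$ we recall a standard argument.
The complete symmetric polynomial of degree $N-i+1$ in $x_1,\dots,x_i$ lies in the ideal generated by the symmetric polynomials of positive degree in $x_1,\dots,x_N$.
We polarize these relations and use them for $i=N,N-1,\dots,1$ in turn.
It follows that $R$ is generated as an $R^{S_N}$-module by the monomials of degree at most $N-i$ in $x_i^1,\dots,x_i^m$ for each $i$.
By averaging over $G$, we see that $R^G$ is generated over $R^{S_N}$ in degrees at most $N(N-1)/2$.
Hence $\beta(W)\leq N^2/2$, which gives the second bound.
\end{proof}

\section{Appendix}\label{sect6}
Here we prove Lemma \ref{block}.
The first lemma is an estimate of the kind studied in \cite{GY}.
The second uses a multilinear version of the Fej\'er kernel, in the manner of the power sum method (see \cite{Montgomery}).

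Let $m=144n$ and $\zeta\in\T^m$.
Let $E_k$ be the average of $\zeta_S$ over all subsets $S\subset[m]$ with $k$ elements.
We set
\[
a=|E_1|,\qquad q=a^2+\frac1m,\qquad f=\sum_{k=1}^nE_k,\qquad H=2\sum_{k=2}^{n}(n-k)\re E_k.
\]

\begin{lemma}\label{sym}
For $1\leq k\leq m$, we have $|E_k|\leq\bigl(3(a+\sqrt{k/m})\bigr)^k$.
\end{lemma}
\begin{proof}
For $|\xi|=\rho$, the inequality of arithmetic and geometric means gives
\[
\prod_{j=1}^m|1+\xi\zeta_j|\leq(1+2\rho a+\rho^2)^{m/2}\leq\exp\bigl(m\rho(a+\rho/2)\bigr).
\]
We take $\rho=k/\bigl(m(a+\sqrt{k/m})\bigr)$.
Then $\rho\leq\sqrt{k/m}$, so the right hand side is at most $3^k$.
Cauchy's estimate gives $\binom mk|E_k|\leq(3/\rho)^k$, and $\binom mk\geq(m/k)^k$.
\end{proof}

\begin{lemma}\label{pointwise}
The inequality $|f|^2-H\leq168\,nq$ holds on $\T^m$.
\end{lemma}
\begin{proof}
Suppose first that $a\geq1/12$.
For an ordering of $[m]$, let $S_k$ be the set of its first $k$ elements.
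Then $f$ is the average of $\sum_{k=1}^n\zeta_{S_k}$ over all orderings.
For $k<l$, the average of $\zeta_{S_l}\overline{\zeta_{S_k}}$ is $E_{l-k}$.
Hence by convexity,
\[
|f|^2\leq n+2(n-1)\re E_1+H.
\]
Thus $|f|^2-H\leq n(1+2a)\leq n(144a^2+24a^2)\leq168nq$.

Next suppose that $a<1/12$.
For $k\leq n$ we have $3(a+\sqrt{k/m})\leq1/2$, and the Cauchy--Schwarz inequality gives $(a+\sqrt{k/m})^2\leq(k+1)q$.
By Lemma \ref{sym}, the sum $\Sigma=\sum_{k=2}^n|E_k|$ satisfies
\[
\Sigma\leq\sum_{k\geq2}2^{-k}=\frac12,\qquad\Sigma\leq9q\sum_{k\geq2}(k+1)2^{2-k}=72q.
\]
Therefore $|f|^2\leq2a^2+2\Sigma^2\leq2a^2+\Sigma\leq74q$ and $|H|\leq2(n-1)\Sigma\leq144(n-1)q$.
It follows that $|f|^2-H\leq144nq$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{block}]
We use the functions above in the variables $\zeta_j$ with $j\in J$.
We have $\int H\,d\mu=0$ by \eqref{moment}, and $\int a^2d\mu\leq1/m+1/n$ by \eqref{corr}.
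Integrating Lemma \ref{pointwise}, we obtain
\[
\|f\|^2\leq168\,n\left(\frac1n+\frac2m\right)=168\cdot\frac{73}{72}<171.
\]
Since $f(1)=n$, the function $nf/171$ is a test function of size $n^2/171$ on $J$.
\end{proof}

\end{document}
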